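# The o-minimal Hauptvermutung for maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** A definable map to a space of dimension at least 2 need not be triangulable, and the topological types of such maps have moduli. We show that the Hauptvermutung nevertheless holds for all of them when the target is kept fixed. In particular, two semialgebraic maps on locally closed sets which are right equivalent in some o-minimal structure are semialgebraically right equivalent. We also show that, in a definable family of maps, both definable and topological right equivalence are definable relations. Hence polynomial maps of bounded degree have a complete semialgebraic invariant for topological right equivalence.

*Mathematics Subject Classification.* 03C64, 14P10, 57Q25, 58K15.

*Key words.* Hauptvermutung, o-minimal structure, right equivalence, isotopy extension.

The principal results are theorem 2.1, the Hauptvermutung for maps, and theorem 3.1, on their moduli.

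## §1. Triangulation after a change of base

Let $R$ be a real closed field, $I=[0,1]$, and $\mathcal S\subset\mathcal S'$ o-minimal structures expanding the field. We speak of $\mathcal S$-sets, $\mathcal S'$-maps, etc. The word *definable* refers to one structure, fixed during an argument. *Compact* means definable, closed and bounded.

We use [v] and [R-S] freely. In particular, a definable family of continuous maps is jointly continuous over each cell of some partition of the parameter set. The compactness theorem and definable choice give the following principle, which we call *uniformity*. If, in every elementary extension, each member of a definable family admits a definable object with a given first-order property, then these objects can be chosen to form a definable family.

For a set $X\subset B\times R^n$ *over* $B$ we write $X_b$, $X|C$ and $\pi^*X$ for fibres, restrictions and pull-backs. A continuous map is regarded, through its graph, as a set over its target. An *isomorphism over* $B$ is a homeomorphism commuting with the projections. An isotopy *of* a set starts at the identity. A homeomorphism *preserves* a complex if it maps each cell onto itself. All complexes are finite.

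We need the following results of Shiota on functions.

**(H1)** ([S₁], theorem 2.2.) Let $\phi$ be a definable continuous function on $|K|$, and let $A_i$ be finitely many compact subsets. There is a definable homeomorphism $a$ preserving $K$ such that $\phi a$ is PL and the $a^{-1}(A_i)$ are polyhedra. If $\phi$ is PL, one can have $\phi a=\phi$.

**(H2)** ([S₁], complement of theorem 2.2.) Let $\phi,\phi'$ be PL functions on compact polyhedra. Let $h$ be a definable homeomorphism with $\phi'h=\phi$ which carries subpolyhedra $A_i$ to subpolyhedra. There is a PL homeomorphism $h'$ with $\phi'h'=\phi$ and $h'(A_i)=h(A_i)$.

**(H3)** By (H1) and (H2), if $\phi,\phi'$ are PL, a definable homeomorphism $h:|K|\to|K'|$ with $\phi'h=\phi$ factors as $ah'c$. Here $h'$ is PL, $a$ preserves $K'$ and $\phi'$, and $c$ preserves $K$ and $\phi$.

**(H4)** ([S₂], fact 2.5.) Two non-negative PL functions on $|K|$ with the same zero set agree near it after a PL homeomorphism which preserves $K$ and fixes the zero set.

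Two elementary devices are used throughout.

*Transport.* Let $p:K\to L$ be simplicial. A point $x$ over $b=\sum b_ww$ is uniquely written in its simplex as $\sum b_wx_w$, where $p(x_w)=w$ and $w$ runs over the vertices of the carrier of $b$. For $b'$ with the same carrier, set $T_{b'}x=\sum b'_wx_w$. This is a homeomorphism of fibres which respects the simplexes. It is semialgebraic and continuous in $(x,b')$, and $|T_{b'}x-x|\le C|b'-b|$.

Thus two maps to $|L|$ with the same carrier at every point give isomorphic pull-backs. Also, a homeomorphism preserving $L$ lifts to one preserving $K$. By (H1) we can therefore retriangulate $|L|$ compatibly with given definable sets and keep $p$ simplicial.

*The Alexander trick.* Let $p$ be linear on each cell of a cell complex. Coning a cell from an interior point commutes with $p$. Hence a homeomorphism of a subcomplex which preserves the cells and $p$ extends to such a homeomorphism of the whole complex, continuously in parameters. Applying the Alexander isotopy cell by cell, we see that every such homeomorphism is isotopic to the identity through such homeomorphisms.

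Call a continuous definable map $\pi:\hat B\to B$ of compact sets *soft* if there is a continuous definable family $\omega_\epsilon:B\to\hat B$, $0<\epsilon\le\epsilon_0$, with $\pi\omega_\epsilon\to\mathrm{id}$ uniformly as $\epsilon\to0$. Soft maps are surjective, and their composites are soft.

**Lemma 1.1.** *Let $B$ be compact and $c:B\to R^m$ bounded and definable. There are a soft map $\pi:\hat B\to B$ and finitely many continuous definable maps $y_i:\hat B\to R^m$ such that, for each $b\in\hat B$, $c\pi(b)$ is one of the $y_i(b)$.*

*Proof.* Partition $B$ into cells on which $c$ is continuous. Let $Z$ be the frontier of one cell. Extend the restriction of $c$ to that cell to a continuous map $c_1$ from $B-Z$ to a closed ball $E$ with centre 0. Set $\hat B=\operatorname{graph}c_1\cup(Z\times E)$, and let $y_1$ be the projection to $E$. It suffices to show that $\hat B\to B$ is soft, since we can then repeat the construction with the pull-backs of the other $c_i$.

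We may assume $Z\ne\emptyset$. Let $\rho$ be the distance from $Z$. The set $Z\times E$ is a neighbourhood deformation retract in $\hat B$. Cutting off the deformation in time, we get a continuous family of maps $r_\epsilon:\hat B\to\hat B$ which fix $Z\times E$, carry $\{\rho\le\epsilon\}$ into it, and tend to the identity. For $b\notin Z$ write $r_\epsilon(b,c_1(b))=(b',y)$, and set
$$\omega_\epsilon(b)=\big(b',\min(1,\rho(b)/\epsilon)\,y\big).$$
For $b\in Z$ set $\omega_\epsilon(b)=(b,0)$. This is the required family. ∎

**Lemma 1.2.** *A definable family of non-empty compact subsets of a cube is contained in a definable family parametrized by a compact set, injectively and continuously for the Hausdorff metric. The maximal dimension of the members is the same in both families.*

*Proof.* A definable path of members has a Hausdorff limit. The limit is a fibre of the frontier of the total space of the path, so its dimension is no greater. These limits form a definable family ([W], §2, following van den Dries).

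With the Hausdorff metric this family is a definable metric space in which every definable path converges. Hence it has no infinite definable discrete subset. By the main theorem of [W], a definable metric space without such a subset is definably homeomorphic to a definable subset of a Euclidean space. That subset is compact. ∎

**Lemma 1.3.** *Let $W\subset R^m\times R^n$ be compact, with nowhere dense fibres over $R^m$. After a polynomial change of coordinates in $R^n$, the set $W$ is covered by the graphs of finitely many continuous definable functions on $R^m\times R^{n-1}$. One change serves for finitely many $W$.*

*Proof.* As in [S₁] we project along polynomial curves. Let $n\ge2$, and consider the curves $\gamma(u)=(a+q(u),u)$ with $\deg q\le N$ and $q(0)=0$.

Fix $v\in R^m$. Apart from finitely many exceptional heights $u$, the horizontal slices of $W_v$ have dimension $\le n-2$. Consider the tuples $(\gamma,u_0,\dots,u_N)$ with distinct non-exceptional $u_i$ and $\gamma(u_i)\in W_v$. By interpolation they form a set of dimension $\le(N+1)+(N+1)(n-2)$. So the curves meeting $W_v$ in an infinite set form a set of dimension $\le(N+1)(n-2)$.

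For large $N$ we have $m+(N+1)(n-2)<N(n-1)$. Hence a generic $q$ occurs in none of these curves, for any $v$. After the change $(x',u)\mapsto(x'-q(u),u)$, the set $W$ is finite over $R^m\times R^{n-1}$. For $n=1$ this holds already.

Triangulate the image of $W$ so that $W$ consists of continuous sections over each open simplex. A section extends continuously to the closed simplex, because its set of limits at a point is finite and definably connected. Extend it further by the Tietze theorem. ∎

Call an $\mathcal S'$-set $X$ over $B$ *fibred* if $X_b=A_{\phi(b)}$ for some $\mathcal S$-set $A$ and some $\mathcal S'$-map $\phi$, not necessarily continuous. A map over $B$ is fibred if its graph is.

Changing the base to improve a map is an idea of Sabbah [Sa] and Teissier [Te]. We need the following form of it.

**Theorem 1.4.** *Let $B$ be a compact $\mathcal S'$-set and $Q\subset R^n$ a compact semialgebraic set. Let $\mathcal A$ be a finite family of $\mathcal S'$-subsets of $B\times Q$, and $\mathcal A_0$ a subfamily of fibred sets. There are a simplicial map $K\to L$, a soft $\mathcal S'$-map $\pi:|L|\to B$ and $\mathcal S'$-isomorphisms $\Phi,\Psi:|K|\to|L|\times Q$ over $|L|$ such that:*

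*(1) $\Phi^{-1}(\pi^*A)$ is a union of open simplexes for $A\in\mathcal A$;*

*(2) $\Psi$ is fibred, and $\Psi^{-1}(\pi^*A)=\Phi^{-1}(\pi^*A)$ for $A\in\mathcal A_0$.*

*Proof.* We use induction on $n$. For $n=0$, triangulate $B$. In general we may enlarge $Q$, after adding $B\times Q$ to $\mathcal A_0$.

For each $A$, apply lemma 1.2 to the boundaries of the fibres $A_b$, adding a point to make them non-empty. Apply lemma 1.3 to the resulting compact families. When $A\in\mathcal A_0$, do both within $\mathcal S$. Then apply lemma 1.1 to the maps which give the parameter of the boundary of $A_b$.

After a soft change of base and a change of coordinates we are in the following situation. We have $Q=Q'\times[-M,M]$. There are continuous functions
$$-M=\xi_1\le\dots\le\xi_k=M,\qquad -M=\zeta_1\le\dots\le\zeta_l=M$$
on $B\times Q'$. The $\zeta_j$ are fibred, and at each point their values occur among those of the $\xi_i$. The graphs of the $\xi_i$ cover the boundaries of all the $A_b$. The graphs of the $\zeta_j$ do so for $A\in\mathcal A_0$.

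Let $\mathcal A_0'$ consist of the subsets of $B\times Q'$ defined by the conditions
$$\zeta_i(x)=\zeta_j(x),\qquad (x,\zeta_j(x))\in A,\qquad \big(x,\tfrac12(\zeta_j+\zeta_{j+1})(x)\big)\in A\qquad(A\in\mathcal A_0).$$
Let $\mathcal A'$ contain these sets, the analogous sets for the $\xi_i$ and $A\in\mathcal A$, and the sets $\{\xi_i=\zeta_j\}$. The induction hypothesis gives $K',\Phi',\Psi'$.

Let $\tilde\xi_i,\tilde\zeta_j$ be the linear interpolations of $\xi_i\Phi',\zeta_j\Phi'$ on the barycentric subdivision of $K'$. At every point they satisfy the same equalities and strict inequalities as the functions they interpolate. On $|K'|\times[-M,M]$ set
$$\Phi(x,\tilde\xi_i(x))=(\Phi'x,\xi_i\Phi'x),\qquad\Psi(x,\tilde\zeta_j(x))=(\Psi'x,\zeta_j\Psi'x),$$
and extend linearly on the vertical segments in between. These maps are isomorphisms, and (2) holds by the choice of $\mathcal A'_0$. Finally subdivide so that the graphs are subcomplexes and the projection is simplicial. ∎

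## §2. o-minimal Hauptvermutung for maps

A *right equivalence* from $f:X\to R^p$ to $g:Y\to R^p$ is a homeomorphism $h:X\to Y$ with $gh=f$.

**Theorem 2.1.** *Let $X$ and $Y$ be locally closed $\mathcal S$-sets. Let $f:X\to R^p$ and $g:Y\to R^p$ be $\mathcal S$-maps, not necessarily continuous. Every $\mathcal S'$-definable right equivalence from $f$ to $g$ is $\mathcal S'$-isotopic, through right equivalences, to an $\mathcal S$-definable one.*

For sets, the Hauptvermutung was proved by Shiota and Yokoi [S-Y] in the subanalytic case and by Shiota [S₁] in every o-minimal structure. Continuous functions on compact sets are also treated in [S₁]. These results rest on a triangulation of the given object. Proper Thom maps are triangulable [S₃], but already $(x,y)\mapsto(x,xy)$ is not, and polynomial maps have topological moduli [Th], [N]. I know of no earlier Hauptvermutung which covers maps with blowing-up. The target must be kept fixed, as the example in §3 shows.

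Discontinuous maps are needed for the induction. They also give a statement about infinite families of subsets. By elimination of imaginaries, the condition that $h(X_c)=Y_c$ for all members of two definable families has the form $gh=f$.

We deduce theorem 2.1 from two theorems on simplicial maps. A *block* over a simplex $\tau$ is a simplicial pair $(W,W')$ with a simplicial map $W\to\tau$ such that $W'\supset W|\partial\tau$. Write $U=\operatorname{Int}\tau$ and $\delta(b)=\operatorname{dist}(b,\partial\tau)$, with $\delta=1$ if $\tau$ is a point. For $b\in\partial\tau$, let $\ell_b$ be the segment from $b$ to the barycentre.

A *model* $(M,M',F,t)$ consists of compact polyhedra $M\supset M'\supset F$ and a PL function $t\ge0$ on $M$ with zero set $F$. For $x\in F$, let $d(x)$ be the largest $j$ such that the germ of the model at $x$ is PL isomorphic to the product of $R^j$ with a germ of a model. This is the intrinsic dimension studied by Akin [A]. By (H4) it does not depend on $t$. By (H2) it is therefore invariant under homeomorphisms of $(M,M',F)$ definable in any o-minimal structure. It is unchanged by extension of the field.

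For a block we define $d$ on $W'$ as follows.

- Over $b\in\partial\tau$ use the model $(W|\ell_b,W'|\ell_b,W_b,t)$, where $t$ is the parameter of $\ell_b$.
- Over $b\in U$ use the model $(W_b,W'_b,W'_b,t)$, with any admissible $t$.

Then $d$ is invariant under definable isomorphisms of blocks. By transport it is constant on open simplexes.

**Theorem 2.2.** *Let $(W,W')$ be a block.*

*(1) A definable isotopy of $W'|U$ over $U$ which preserves $d$ extends to a definable isotopy of $W|U$ over $U$. The maximal displacement over $b$ need increase by at most $\delta(b)$.*

*(2) A definable isotopy of $W'$ over $\tau$ which preserves $d$ extends to a definable isotopy of $W$ over $\tau$.*

**Theorem 2.3.** *Let $h:(X,X')\to(Y,Y')$ be an $\mathcal S'$-isomorphism of blocks over $\tau$ whose restriction to $X'$ is $\mathcal S$-definable. Then $h$ is $\mathcal S'$-isotopic over $\tau$, relative to $X'$, to an $\mathcal S$-isomorphism.*

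We begin with an approximate form of theorem 2.2.

**Lemma 2.4.** *Let $(M,M',F,t)$ be a model, $g$ a definable isotopy of $F$ preserving $d$, and $\epsilon>0$. Then $g$ is within $\epsilon$ of the restriction of a definable isotopy of the model.*

*Proof.* Call a path of homeomorphisms of $F$ *good* if it can be approximated arbitrarily well by restrictions of paths of automorphisms of the model. It suffices to show that $g$ is good. Products, inverses and uniform limits of good paths are good.

It follows that $g$ is good if $I$ is a finite union of intervals $[s_0,s_1]$ on which $g_sg_{s_0}^{-1}$ is good. It is even enough to know this for the intervals which miss a fixed finite set. Indeed, the factors belonging to short intervals around its points are near the identity, and the other factors are equicontinuous.

Let $K$ triangulate the model, with $t$ linear on simplexes. Paths which preserve $K$ are good by the Alexander trick.

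A *chart of index* $j$ is an open part of the model identified with an open part of $R^j\times(\text{a conical model})$, such that $d=j$ on the *axis* $R^j\times\{\text{vertex}\}$. At the other points of $F$ in the chart we have $d>j$. For a simplex $\alpha$ in $F$, the open star of its barycentre in the barycentric subdivision is a chart of index $d(\operatorname{Int}\alpha)$. This is because a homothety carries the star into an arbitrarily small neighbourhood of the barycentre and multiplies $t$ by a constant. So $\{d\ge j\}$ is open in $F$ and is covered by finitely many charts of index $\ge j$.

We prove by downward induction on $j$ that $g$ is good if its closed support lies in $\{d\ge j\}$.

*Step 1. Reduction to one chart.* Subdivide $K|F$ to $K_1$ so that every closed vertex star which meets the support lies in one of these charts. By (H3), applied to the time function on $F\times I$, we have $g_s=a_sg'_sc_s$. Here $a_s$ and $c_s$ preserve $K_1$, and the track of $g'$ is PL.

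Realize $K_1$ with rational vertices. The track is a simplicial isomorphism between two subdivisions of $K_1\times I$, both simplicial over a subdivision of $I$. By the Tarski–Seidenberg principle we can move all their vertices to real algebraic positions, keeping these properties and the carriers. This only changes $a$ and $c$ and reparametrizes $I$. Now the track and its inverse have an integer Lipschitz constant.

Let $\lambda_1,\lambda_2,\dots$ be the barycentric coordinates of $K_1$, and set $\Lambda_i=\lambda_1+\dots+\lambda_i$. For $0\le s\le1/N$ set
$$\gamma_s=g'_{s_0+s}(g'_{s_0})^{-1},\qquad\gamma^i_s(x)=\gamma_{\Lambda_i(x)s}(x).$$
This is Hudson's method of fragmentation. For a large integer $N$, each $\gamma^i_s$ is a homeomorphism. Indeed, for given $y$ the equation $u=s\Lambda_i(\gamma_u^{-1}y)$ has exactly one solution, since its right side has Lipschitz constant $<1$.

Thus $\gamma$ is the product of the isotopies $(\gamma^{i-1})^{-1}\gamma^i$. Each of these preserves $d$ and is supported in one closed vertex star. It also preserves every simplex which misses the support of $g$. So it either preserves $K_1$ or is supported in a chart. Since $g'_0$ preserves $K_1$, we may assume that $g$ is supported in a chart, and by induction that its index is $j$.

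*Step 2. The axis.* Let $u$ be the restriction of $g$ to the axis. Let $\lambda$ be a function from the cone to $I$ which has small support and equals 1 at the vertex. Then $(y,z)\mapsto(u_{\lambda(z)s}(y),z)$ is an isotopy of the model supported in the chart. Dividing by it, we may assume that $g$ fixes the subcomplex $\Sigma=\{d\le j\}$ pointwise.

*Step 3. Cutting off.* After a subdivision, let $\rho\ge0$ be a function on $F$ which is linear on simplexes and has zero set $\Sigma$. For each $s$, (H1) and (H4) give $a_s$ preserving $K$ with $\rho g_s^{-1}a_s=\rho$ near $\Sigma$. By the Alexander trick over $\rho$, we may assume that $a_s$ fixes $\Sigma$.

By uniformity, $a_s$ and the width of the neighbourhood are definable in $s$. They are therefore continuous outside a finite set. On a compact interval $[s_0,s_1]$ which misses that set,
$$g_sg_{s_0}^{-1}=a_s\,\gamma_{s-s_0}\,a_{s_0}^{-1}.$$
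Here the isotopy $\gamma$ preserves $d$, fixes $\Sigma$, and preserves $\rho$ near $\Sigma$.

Let $\lambda$ take values in $I$, vanish near 0 and equal 1 on $[\eta,\infty)$. For small $\eta$, the maps $x\mapsto\gamma_{\lambda(\rho(x))s}(x)$ form an isotopy supported in $\{d>j\}$. It is good by induction, and it tends to $\gamma$ as $\eta\to0$. ∎

Next we pass from segments to a simplex. Say that a family of maps over $U$ *tends to* a map $k$ over $\partial\tau$ if the closure of its graph meets the part over $\partial\tau$ only inside the graph of $k$. For families of homeomorphisms this notion is compatible with products and inverses. If both maps are continuous, so is their union. The graph of an isotopy includes the time coordinate.

**Lemma 2.5.** *Let $k$ be a definable isomorphism over $\partial\tau$ between two blocks over $\tau$. Suppose that, for all $b\in\partial\tau$ and $\epsilon>0$, there is a definable isomorphism of the pairs over $\ell_b$ which is within $\epsilon$ of $k$ over $b$. Then $U$ has a finite definable open cover $\{U_i\}$ with definable isomorphisms $k^i$ of the pairs over $U_i$ which tend to $k$. The same holds for isotopies.*

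*Proof.* For $x\in\ell_b\cap U$ take $\epsilon=\delta(x)$. Restrict the given isomorphism to the fibre over a point of $\ell_b\cap U$ sufficiently near $b$, and transport it to $x$. We obtain an isomorphism $k_x$ of fibres with the following property, where $C$ is a constant:

$(*)$ every point of the graph of $k_x$ is at distance $<C\delta(x)$ from the graph of $k$.

By uniformity, $k_x$ can be chosen definably in $x$. Trivialize the blocks over $U$, and partition $U$ into cells on which $k_x$ is continuous in $x$. Extend the family from each cell to a neighbourhood by a retraction. Since $(*)$ is an open condition, it persists on a smaller neighbourhood. ∎

*Proof of theorem 2.2.* Suppose isotopies $e^i$ are given over the sets of an open cover $U_1,\dots,U_m$. Take a partition of unity $\lambda_i$ subordinate to the cover, with partial sums $\Lambda_i$. As in the proof of the Hurewicz uniformization theorem, set
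$$e_s=\big(e^m_{\Lambda_ms}(e^m_{\Lambda_{m-1}s})^{-1}\big)\circ\dots\circ\big(e^1_{\Lambda_1s}(e^1_{0})^{-1}\big).\tag{P}$$
The $i$-th factor is the identity where $\lambda_i=0$, so $e$ is defined everywhere. If all the $e^i$ are replaced by one isotopy $g$, the product telescopes to $g_s$. Hence, if each $e^i$ tends to $g$, so does $e$.

(1) Write $(W,W')|U=U\times(P,P')$, and let $g_b$ be the given isotopies of $P'$. Let $t:P\to I$ be simplicial with zero set $P'$. Lemma 2.4 approximates each $g_b$ by isotopies of $P$ over $t$.

The proof of lemma 2.5 applies to the base $U\times[0,1/2]$. Here $U\times\{0\}$ replaces $\partial\tau$, the segments are $\{b\}\times[0,1/2]$, and $t$ replaces $\delta$. With (P) it gives a continuous family $E_b$ of $t$-preserving isotopies of $\{t\le1/2\}$ which extend $g_b$.

The required extension is $x\mapsto E_{b,\lambda s}(x)$, where $\lambda=\max(0,1-t(x)/\eta(b))$ and $\eta$ is a sufficiently small positive continuous definable function on $U$.

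(2) Let $g$ be given. Apply lemma 2.4 to the models over the segments $\ell_b$, and then use lemma 2.5 and (P). We get an isotopy $e$ of $(W,W')$ which equals $g$ over $\partial\tau$. Extend $e^{-1}g$ over $U$ by (1). The displacement of the extension tends to 0 at $\partial\tau$, so it continues there by the identity. Compose it with $e$. ∎

For theorem 2.3 we need to recognize families of cells.

**Lemma 2.6.** *Let $K_1\to L$ and $K_2\to L$ be simplicial. Suppose that $K_1$ subdivides a complex of convex cells, each mapped linearly onto a simplex of $L$. Let $H:|K_1|\to|K_2|$ be an $\mathcal S'$-isomorphism over $|L|$ which carries each cell to a subcomplex. Then there is a semialgebraic isomorphism $k$ over $|L|$ with $k(\sigma)=H(\sigma)$ for every cell $\sigma$.*

*Proof.* Suppose $k$ is defined on $\partial\sigma$, and let $\tau$ be the image of $\sigma$. If $\tau$ is a point, use (H2) and the Alexander trick.

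Otherwise $\partial\sigma\supset\sigma|\partial\tau$. For each $b\in\partial\tau$, (H2) gives a PL isomorphism $\omega:\sigma|\ell_b\to H(\sigma)|\ell_b$ with the same effect on faces as $H$. Extend $\omega^{-1}k$ from $(\partial\sigma)|\ell_b$ by the Alexander trick. This shows that $k$ extends semialgebraically over $\ell_b$. By lemma 2.5 there are semialgebraic isomorphisms $k^i:\sigma|U_i\to H(\sigma)|U_i$ which tend to $k$.

Choose an interior point of each convex fibre $\sigma_x$, continuously in $x\in U$. Coning from this point and the Alexander isotopy $A_\lambda$ do not increase displacement. Compose $k^i$ with the fibrewise cone on the map $(k^i)^{-1}k$ of $\partial\sigma_x$. Then $k^i$ equals $k$ on $\partial\sigma_x$ and still tends to $k$.

Now join $k^1$ and $k^2$ by $k^1\circ A_\lambda((k^1)^{-1}k^2)$, where $\{1-\lambda,\lambda\}$ is a partition of unity subordinate to $\{U_1,U_2\}$. The result tends to $k$. Continuing with the other $U_i$, we extend $k$ over $\sigma$. ∎

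*Proof of theorem 2.3.* If $\tau$ is a point, all conditions below concerning $\partial\tau$ are vacuous. Let $h'=h|X'$. Write $(X,X')|U=U\times(P_X,P_X')$, and similarly for $Y$.

Let $o$ be the barycentre. The $\mathcal S$-isotopies $s\mapsto(h'_o)^{-1}h'_{(1-s)o+sb}$ preserve $d$, because $h'$ extends to $h$. By theorem 2.2,(1) we can therefore change the trivialization of $X$, within $\mathcal S$, so that $h'_b=h'_o$ for all $b\in U$.

Let $G$ be the set of homeomorphisms $P_X\to P_Y$ which extend $h'_o$. For $\phi\in G$, place its graph in $X_b\times Y_b$, and let $r(b,\phi)>0$ be the largest distance of a point of this graph from the graph of $h'$ over $\partial\tau$.

A *solution* is an isomorphism $X\to Y$ over $\tau$ which extends $h'$. Equivalently, it is a continuous family $k_b\in G$, $b\in U$, with $r(b,k_b)\to0$ as $b\to\partial\tau$. A solution over $\pi:\hat B\to\tau$ is an isomorphism $\pi^*X\to\pi^*Y$ which extends $\pi^*h'$.

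*Descent.* Let $\pi$ be soft. Choose a positive continuous $\mathcal S$-function $\eta<\delta$ on $U$ such that, for $|b'-b|<\eta(b)$, the trivializations move points by less than $\delta(b)$ between the fibres over $b$ and $b'$. Softness gives a continuous definable map $\omega:U\to\hat B$ with $|\pi\omega(b)-b|<\eta(b)$.

If $\hat k$ is a solution over $\hat B$, then $b\mapsto\hat k_{\omega(b)}$ is a solution, since
$$r(b,\hat k_{\omega(b)})\le r(\pi\omega(b),\hat k_{\omega(b)})+2\delta(b).$$
Isotopies descend in the same way. The descent of $\pi^*k$ is isotopic to $k$ along the segments from $b$ to $\pi\omega(b)$. Fibred solutions descend to fibred solutions. If $\pi$ is soft in $\mathcal S$, then $\mathcal S$-solutions descend to $\mathcal S$-solutions.

*Statement 1. The solution $h$ is isotopic to a fibred solution.*

Form the $\mathcal S$-sets $Z_1=X\cup_{X'}X$ and $Z_2=X\cup_{h'}Y$ over $\tau$, and the isomorphism $H=\mathrm{id}\cup h$. An isomorphism $Z_1\to Z_2$ which respects the two halves is a pair $u:X\to X$, $w:X\to Y$, and $wu^{-1}$ is a solution. So it suffices, after a soft change of base, to deform $H$ to a fibred isomorphism while respecting the halves.

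By theorem 1.4, used within $\mathcal S$, we may assume that $Z_1$ and $Z_2$ are simplicial over one complex $L_1$, with the halves as subcomplexes. Apply theorem 1.4 again. Let $\mathcal A_0$ consist of the simplexes of $Z_2$. Let $\mathcal A$ contain also the sets $H(\sigma)$ for the simplexes $\sigma$ of $Z_1$, and the sets $\alpha\times Q$ for $\alpha\in L_1$. We get $K\to L$, $\pi$, $\Phi$ and $\Psi$.

The map $\pi$ sends open simplexes into open simplexes. So its linear interpolation $\pi_0$ on the barycentric subdivision has the same carriers. Transport gives fibred isomorphisms from the $\pi^*Z_i$ to the polyhedra $\pi_0^*Z_i$. Subdivide so that these polyhedra and $K$ are simplicial over $L$. The sets $(\pi_0^*\sigma)|\alpha$, $\alpha\in L$, form complexes of convex cells.

Lemma 2.6, applied to $\Phi^{-1}H$, gives a semialgebraic isomorphism $k$. Both $k^{-1}\Phi^{-1}H$ and $\Psi\Phi^{-1}$ preserve the cells. By the Alexander trick, $H$ is isotopic to $\Phi k$, and then to $\Psi k$, which is fibred.

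*Statement 2. A fibred solution $k$ is isotopic to an $\mathcal S$-solution.*

This is trivial if $\tau$ is a point. By lemma 1.2, applied to graphs, the $k_b$ lie in a subset of $G$ which is parametrized homeomorphically by a bounded $\mathcal S$-set $V\subset R^m$. Set
$$E=\{(b,r,r\phi):b\in U,\ \phi\in V,\ r=r(b,\phi)\}\cup(\partial\tau\times\{0\}\times\{0\}).$$
The solutions with values in $V$ are exactly the continuous sections of $E\to\tau$, and likewise for homotopies. Apply theorem 1.4 within $\mathcal S$, and use descent. It then suffices to treat an $\mathcal S'$-section $\kappa$ of a simplicial map $K\to L$, with values in a union $E$ of open simplexes.

We argue as in lemma 3.3 of [S₁]. By (H1) and the Alexander trick, there is an isotopy $\theta_s$ preserving $L$ such that the sets $(\kappa\theta_1)^{-1}(\sigma)$, $\sigma\in K$, are subcomplexes of a subdivision $L'$. The sections $\kappa_s(b)=T_b\,\kappa(\theta_sb)$ stay in $E$.

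Interpolate $\kappa_1$ linearly on the barycentric subdivision of $L'$. The result is a PL section which lies at each point in the same open simplex as $\kappa_1$. The linear homotopy joins the two sections within $E$. ∎

We now break an arbitrary map into blocks. Let $Z\ne\emptyset$ be compact of dimension $n$, and let $f:Z\to R^p$ be definable. Composing with a homeomorphism onto an open cube, we assume that $f$ is bounded.

Let $D$ be the closure of the set of points where $f$ is discontinuous or $Z$ has local dimension $<n$. Then $\dim D<n$. Let $B$ be the closure of $f(Z-D)$, and set $\nu=\dim B$. Removing from $Z-D$ a further set of dimension $<n$ does not change $B$. Call $(n,\nu)$, ordered lexicographically, the *complexity* of $(Z,f)$. The empty set has least complexity.

**Lemma 2.7.** *There are finitely many simplexes $\tau_i$, and definable homeomorphisms $\pi_i$ of their interiors onto disjoint open subsets $B_i$ of $B$, with the following properties.*

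*(1) $\dim(B-\bigcup B_i)<\nu$.*

*(2) Set $O_i=f^{-1}(B_i)-D$. Let $W_i\subset\tau_i\times Z$ be the closure of the graph of $\pi_i^{-1}f|O_i$, and let $W_i'$ be the frontier of that graph. Then $(W_i,W_i')$ is definably isomorphic over $\tau_i$ to a block.*

*Proof.* Apply theorem 1.4 to the graph of $f|Z-D$, regarded as a set over $B$. Choose a definable section $c$ of the resulting surjection $\pi:|L|\to B$. It is continuous on an open set $B^\circ$ whose complement has dimension $<\nu$. Retriangulate $|L|$ so that $c(B^\circ)$ is a union of open simplexes. Take for the $\tau_i$ the closures of those of dimension $\nu$, and for the $\pi_i$ the restrictions of $\pi$. ∎

Set $Z'=Z-\bigcup O_i$. The sets $O_i$ are open and disjoint, and $W_i'$ projects onto the frontier of $O_i$. So $Z$ is obtained from the compact set $Z'$ by attaching the blocks along the $W_i'$.

Define $f'$ on $Z'$ by letting $f'(z)$ consist of $f(z)$ and a code for the set
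$$\{(i,b,d(b,z)):(b,z)\in W_i'\}.$$
The code can be chosen definably, by elimination of imaginaries. This set is empty for $z$ outside a set of dimension $<n$, and $f(Z'-D)\subset B-\bigcup B_i$. Hence:

**(a)** $(Z',f')$ has smaller complexity than $(Z,f)$.

Suppose now that $Z$ is the disjoint union of compact sets $X$ and $Y$. Then $Z'=X'\sqcup Y'$, and each block has an $X$-part and a $Y$-part. We speak of right equivalences $X\to Y$ with respect to $f$, and $X'\to Y'$ with respect to $f'$. The set $D$ is defined by topological conditions, and $d$ is invariant. So the following statements hold for homeomorphisms in any larger structure.

**(b)** A right equivalence $h:X\to Y$ induces isomorphisms $\mathrm{id}\times h$ from the $X$-parts to the $Y$-parts of the blocks. It restricts to a right equivalence $X'\to Y'$.

**(c)** A right equivalence $h':X'\to Y'$ induces $d$-preserving isomorphisms $\mathrm{id}\times h'$ from the $X$-parts to the $Y$-parts of the $W_i'$. Any extensions of these to isomorphisms of the blocks combine with $h'$ to give a right equivalence $X\to Y$.

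*Proof of theorem 2.1.* Pass to the one-point compactifications, and give the points at infinity a common new value. Thus $X$ and $Y$ are compact. We use induction on the complexity of $Z=X\sqcup Y$ with the map $f\sqcup g$. Carry out the construction above within $\mathcal S$.

Let $h$ be given. By (a), (b) and the induction hypothesis, $h|X'$ is joined by an $\mathcal S'$-isotopy $h'_s$ of right equivalences to an $\mathcal S$-definable one. By (c), the maps $\mathrm{id}\times(h'_0)^{-1}h'_s$ form isotopies of the $X$-parts of the $W_i'$ which preserve $d$. Extend them by theorem 2.2,(2) in $\mathcal S'$, and compose with $\mathrm{id}\times h$. This deforms $h$ to a right equivalence which is $\mathcal S$-definable on $X'$. Now apply theorem 2.3 to each block. ∎

**Remark 2.8.** *For triangulable maps the target may also move. If two $\mathcal S$-triangulable maps of compact sets are right-left equivalent in $\mathcal S'$, they are so in $\mathcal S$.*

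Indeed, take both maps simplicial, and factor the homeomorphism of the targets by (H3). The two outer factors lift by transport. So we may assume that this homeomorphism is PL, and theorem 2.1 applies.

## §3. Moduli of right equivalence

The existence of a homeomorphism is not, on its face, a first-order condition. For right equivalence it turns out to be one, even when the homeomorphism is arbitrary.

**Theorem 3.1.** *Let $f_c:X_c\to R^p$ and $g_c:Y_c\to R^p$, $c\in C$, be definable families of maps on locally closed sets.*

*(1) The set of $c$ for which $f_c$ and $g_c$ are definably right equivalent is definable. The equivalences can be chosen to form a definable family.*

*(2) If $R=\mathbf R$, the set of $c$ for which $f_c$ and $g_c$ are right equivalent by an arbitrary homeomorphism is also definable.*

**Corollary 3.2.** *Let $\mathcal P$ be the space of real or complex polynomial maps of degree $\le k$ from $n$-space to $p$-space. There is a semialgebraic map $\chi:\mathcal P\to\mathbf R^N$ such that $\chi(f)=\chi(g)$ if and only if $f=g\circ h$ for some homeomorphism $h$. There is also such a map for semialgebraic homeomorphisms. In that case $h$ can be chosen with complexity bounded in terms of $n,p,k$.*

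The corollary follows from the theorem by choosing a point in each class definably. For functions, the classification rests on the finiteness theorems of Fukuda [F] and of Benedetti and Shiota [B-S]; see also [K-P]. For $p\ge2$, finiteness fails even up to homeomorphisms of the target [Th], [N]. The corollary says that the classes under right equivalence still form a semialgebraic moduli space.

For (2) we need theorem 2.2 for wild isotopies. Until that is proved, let $R=\mathbf R$, and let homeomorphisms and isotopies be arbitrary. In a model we now require only that $t$ vanish on $F$, and for the models over $b\in U$ we take $t=0$.

Define $d_{\rm top}$ in the same way as $d$, but allow topological isomorphisms of germs. On a block it is constant on open simplexes and invariant under all isomorphisms. Charts are defined as before. They show that $F$, filtered by $d_{\rm top}$, is a CS set in the sense of Siebenmann: it is locally the product of a Euclidean space and the cone on a compact filtered set.

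We use two consequences of the deformation theorem for CS sets ([Si], §§2–6; for manifolds see [E-K]). All isotopies in them preserve the strata.

**(D1)** Suppose the track of a compact set $C$ under $g$ lies in an open set $O$, and $g$ is the identity near a closed set $A$. Then some isotopy supported in $O$ equals $g$ near $C\cup A$.

**(D2)** Suppose open sets $O_1,\dots,O_m$ cover the support of $g$. Then, on sufficiently short time intervals, $g_sg_{s_0}^{-1}$ is a product of $m$ isotopies supported in the respective $O_i$.

**Lemma 3.3.** *Let $g$ be an isotopy of $F$ which preserves $d_{\rm top}$ and moves points by less than $\mu$. Then $g$ is a uniform limit of restrictions of isotopies of the model which move points by less than $\mu$.*

*Proof.* We first ignore $\mu$, but require the approximating isotopies to be supported in a given open set of $M$ containing the support of $g$. Follow the induction in lemma 2.4, with charts inside that open set. Step 1 follows from (D2), and step 2 is unchanged. So $g$ is supported in a chart of index $j$ and fixes the axis.

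For step 3, cover a neighbourhood, in the axis, of its intersection with the support by compact subsets $C_0,\dots,C_j$ of the axis. Do this so that $C_i$ has a neighbourhood $O_i$ in the chart which is a disjoint union of open sets of diameter $<\epsilon$. Let $A$ be the closure of the rest of the axis.

By (D1), some isotopy $e$ supported in $O_0$ equals $g$ near $C_0\cup A$. Divide $e$ by a thin extension of its restriction to the axis, as in step 2. Then $e$ also fixes the axis. Replace $g$ by $e^{-1}g$ and $A$ by $A\cup C_0$, and continue with $C_1$. In the end $g$ has changed by at most $(j+1)\epsilon$ and is supported off the axis. This completes the induction.

Now we control the displacement. Let $N=\dim F$. Cover $F$ by open sets $O_0,\dots,O_N$ of $M$, each a disjoint union of open sets of diameter $<\epsilon$. Divide $I$ into intervals $[s_i,s_{i+1}]$ on which (D2) applies. On the $i$-th interval, approximate the $l$-th factor by an isotopy of the model supported in $O_l\cap V_i$, where $V_i$ is a neighbourhood of $F$. Let $e$ be the concatenation, and make the approximations so close that $e|F$ is within $\epsilon$ of $g$.

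We choose $V_i$ after $e$ has been built on $[0,s_i]$. Take it so thin that, whenever $e_{s_i}(x)\in V_i$, the track of $x$ up to time $s_i$ stays within $\epsilon$ of the track of a point of $F$.

For a point $x$ which moves at all, consider the last $i$ with $e_{s_i}(x)\in V_i$. Up to time $s_i$, the point follows a track in $F$. It then moves by at most $(N+1)\epsilon$ and stops. So for small $\epsilon$ its displacement is less than $\mu$. ∎

**Complement of theorem 2.2.** *Let $(W,W')$ be a real block. Every isotopy of $W'$ over $\tau$ which preserves $d_{\rm top}$ extends to an isotopy of $W$ over $\tau$.*

*Proof.* As in lemma 2.5, lemma 3.3 gives for each $x\in U$ an isotopy of the fibre pair which satisfies $(*)$. The same isotopy serves on a neighbourhood of $x$. Refine this cover to finitely many open sets, each a disjoint union of subsets of such neighbourhoods, and apply (P). This reduces the problem to isotopies which are the identity over $\partial\tau$.

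Let $\mathcal G$ be the group of isotopies of $(W,W')$ over $\tau$ which are the identity over $\partial\tau$. Let $\mathcal H$ be the corresponding group of $d_{\rm top}$-preserving isotopies of $W'$. Both are Polish groups. We must show that the restriction $\mathcal G\to\mathcal H$ is onto.

Let $g\in\mathcal H$ move points by less than $\mu$. Cutting it off in time, which changes it arbitrarily little, we may assume that it is the identity outside a compact part of $U$. Apply lemma 3.3 to each fibre over that part. Each approximation serves on a neighbourhood, and elsewhere we use the identity. Refine to a cover by $m=\dim\tau+2$ sets as above, and apply (P). This shows that $g$ is a limit of restrictions of elements of $\mathcal G$ which move points by less than $2m\mu$.

Hence the restriction has dense image, and the image of every non-empty open set is somewhere dense. By Baire's theorem in $\mathcal G$, the image is not meagre. It is an analytic subgroup, so it is open by the theorem of Pettis ([K], 9.9 and 21.6). An open dense subgroup is the whole group. ∎

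*Proof of theorem 3.1.* We treat (1) and (2) together. In case (2), homeomorphisms are arbitrary and $f'$ is defined with $d_{\rm top}$. It is still definable, because $d_{\rm top}$ is constant on open simplexes. Statements (a), (b) and (c) remain true. As before, we may assume that $X_c$ and $Y_c$ are compact.

*Statement. There is a finite partition of $C$ into cells with the following property. For every definable path $c(s)$ in a cell, each right equivalence $X_{c(0)}\to Y_{c(0)}$ is the start of a continuous family of right equivalences $X_{c(s)}\to Y_{c(s)}$. In case (1) the family is definable.*

We use induction on the maximal complexity of $Z_c=X_c\sqcup Y_c$. Apply lemma 2.7 and uniformity. After a finite partition of $C$, we may assume that the blocks $(W_i,W_i')$ are fixed simplicial objects and that their embeddings in $\tau_i\times Z_c$ are definable and continuous in $c$. By Hardt's theorem we may also assume that the family of pairs $(Z_c,Z'_c)$ is trivial. Refine the partition by applying the induction hypothesis to the family $(Z'_c,f'_c)$.

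Let $h$ be a right equivalence at $c(0)$. By (b) and the induction hypothesis, its restriction continues to a family $h'_s:X'_{c(s)}\to Y'_{c(s)}$. By (c) this gives a continuous family $k_s$ of isomorphisms from the $X$-part to the $Y$-part of the fixed complex $W'_i$. The isotopy $k_0^{-1}k_s$ preserves $d$, or $d_{\rm top}$ in case (2).

Extend this isotopy by theorem 2.2 or its complement, and compose with $\mathrm{id}\times h$. By (c) we obtain right equivalences $h_s$. They are continuous in $s$, because the compact total space over $I$ is a quotient of the union of the total space of the $X'_{c(s)}$ and the $X$-parts of the $W_i\times I$. The statement is proved.

Cells are definably path connected, so the sets in (1) and (2) are unions of cells. In case (1) the same cells serve in every elementary extension. Uniformity then gives a definable family of equivalences. ∎

The proof does not decide which cells occur, so it gives no algorithm. Finally we show that remark 2.8 fails for general maps. The construction follows the idea of Thom's example [Th].

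*Example.* Let $X=[-1,1]\times I\times\{0,1\}$ and $B=\{(r,ry):|r|\le1,\ y\in I\}$. For $k=2,3$ define a continuous semialgebraic map $f_k:X\to B$ by
$$f_k(r,x,i)=\begin{cases}(r,rx^k)&\text{if } i=1\text{ and } r\ge0,\\ (r,rx)&\text{otherwise.}\end{cases}$$
Then $f_2$ and $f_3$ are right-left equivalent in $\mathbf R_{\exp}$, but not semialgebraically.

*Proof.* Let $2^\alpha=3$ and $\psi(x)=\exp(-(-\log x)^\alpha)$, with $\psi(0)=0$. Then $\psi$ is a homeomorphism of $I$, and $\psi(x^2)=\psi(x)^3$. So $(r,x,i)\mapsto(r,\psi(x),i)$ and $(r,ry)\mapsto(r,r\psi(y))$ form an equivalence.

The only infinite fibre of $f_k$ lies over 0 and consists of two intervals. Each component of $B-\{0\}$ defines a bijection between these intervals, by taking limits of pairs of distinct points with the same image. The two bijections are $x\mapsto x$ and $x\mapsto x^k$. Hence any equivalence conjugates $x^2$ to $x^3$ or to $x^{1/3}$ on $I$.

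A semialgebraic conjugacy preserves the leading Puiseux exponents at the two end points. These are $\{2,1\}$ for $x^2$, and $\{3,1\}$ or $\{1/3,1\}$ for the other two maps. ∎
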